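# A quantitative two-phase theorem for harmonic measure in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega_1,\omega_2$ be harmonic measures of any two disjoint domains in $\mathbb R^{n+1}$. We prove that for every $\varepsilon\in(0,1/2]$, all but $\varepsilon$ of their common part is carried by one uniformly rectifiable set with constants at most $\varepsilon^{-C(n)}$. Polynomial dependence on $\varepsilon$ is best possible. This removes the capacity density condition and the smallness hypothesis from the quantitative two-phase theorem of Azzam, Mourgoglou and Tolsa, and it replaces their big piece by nearly the whole overlap. It also gives a universal integrability estimate for the two Poisson kernels.

## 1. Introduction

Throughout, $n\ge1$, and $\Omega_1,\Omega_2\subset\mathbb R^{n+1}$ are disjoint domains (open connected sets). We fix $x_i\in\Omega_i$ and write $\omega_i$ for the harmonic measure of $\Omega_i$ with pole $x_i$. Any mass at infinity is discarded.

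### Known results

If $\omega_1$ and $\omega_2$ are mutually absolutely continuous on a set, then they are $n$-rectifiable there. This is due to Bishop [Bi] in the plane. In general it is due to Azzam, Mourgoglou, Tolsa and Volberg [AMTV], after [KPT] and [AMT1].

The quantitative version is Theorem 1.1 of Azzam, Mourgoglou and Tolsa [AMT2]. They assume that both domains satisfy the capacity density condition (CDC). They consider balls $B$ centered on $\partial\Omega_1\cap\partial\Omega_2$ with $\operatorname{diam}B\le\min_i\operatorname{diam}\partial\Omega_i$, and poles $x_i\in\frac14B$, such that for $S\subset B$,
$$\omega_1(S)\le\varepsilon_1\,\omega_1(B)\quad\Longrightarrow\quad\omega_2(S)\le\varepsilon_2\,\omega_2(2B).\tag{1.1}$$
If $\varepsilon_2$ is small enough, they obtain a uniformly rectifiable set $\Sigma$ such that $\omega_i(\Sigma\cap\partial\Omega_1\cap\partial\Omega_2\cap B)\ge\theta_i>0$. If $x_1$ is a corkscrew point, this intersection also has $\mathcal H^n$ measure at least $c\,r(B)^n$. The dependence of the constants on $\varepsilon_1$ comes from a compactness argument. They obtain almost all of the measure, rather than a fixed portion, for complementary NTA domains satisfying the $A_\infty$ condition at all scales [AMT2, Theorem 1.3].

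Merlo, Mourgoglou and Puliatti [MMP] proved qualitative and quantitative two-phase theorems for elliptic operators with coefficients of Dini mean oscillation type, in the setting of bounded Wiener regular domains with $n\ge2$. Both [AMT2] and [MMP] rest on the Riesz transform criteria of [NTV] and [GT]. Tolsa [To2] recently weakened the flatness hypothesis in the criterion of [GT]. For pairs of subharmonic functions, Allen, Kriventsov and Neumayer [AKN] proved rectifiability of the set where the Alt–Caffarelli–Friedman functional has a positive limit.

### New results

For Radon measures $\mu,\nu$, let $\sqrt{\mu\nu}$ be the measure whose density with respect to $\mu+\nu$ is the geometric mean of the densities of $\mu$ and $\nu$. It dominates the common part $\mu\wedge\nu$, and it vanishes exactly when $\mu\perp\nu$.

A *Lipschitz disc of radius $R$* is the graph, in some orthonormal coordinates, of a $1$-Lipschitz function over a closed $n$-dimensional ball of radius $R$. A closed set $\Sigma$ is *$M$-regular* if:

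* **(R1)** $\mathcal H^n(\Sigma\cap B(x,r))\le Mr^n$ for all $x$ and all $r>0$;
* **(R2)** for all $x\in\Sigma$ and $r>0$, the set $\Sigma\cap B(x,r)$ contains a Lipschitz disc of radius $c_*r$.

Here $c_*=c_*(n)>0$ is fixed in Section 4. Such a set is uniformly rectifiable, and only its upper regularity constant depends on $M$. A union of $k$ sets that are $M$-regular is $kM$-regular.

Define the length scale
$$\ell=|x_1-x_2|\ \text{ if }n\ge2,\qquad \ell=\min\{|x_1-x_2|,\operatorname{diam}\Omega_1,\operatorname{diam}\Omega_2\}\ \text{ if }n=1.$$

**Theorem 1.** *There is $C=C(n)$ with the following property. Let $\Omega_1,\Omega_2$ be any disjoint domains, with any poles. Let $0<\varepsilon\le1/2$ and $M=\varepsilon^{-C}$. Then there are an $M$-regular set $\Sigma$ and a Borel set $E\subset\Sigma\cap\partial\Omega_1\cap\partial\Omega_2$ such that, for $i=1,2$:*

* **(a)** $\sqrt{\omega_1\omega_2}\,(\mathbb R^{n+1}\setminus E)\le\varepsilon$;
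* **(b)** $M^{-1}(r/\ell)^n\le\omega_i(B(x,r))\le M(r/\ell)^n$ *for all $x\in E$ and $0<r\le\ell$;*
* **(c)** $M^{-1}\mathcal H^n|_E\le\ell^n\,\omega_i|_E\le M\,\mathcal H^n|_E$.

Section 6 shows that $M$ must in general be at least a positive power of $1/\varepsilon$.

**Corollary 2.** *Let the domains, the poles and the ball $B$ be arbitrary. Suppose that (1.1) holds for some $\varepsilon_1,\varepsilon_2\in(0,1)$ with $\varepsilon_2\omega_2(2B)<\omega_2(B)$. Then*
$$\delta:=\min\{\varepsilon_1\omega_1(B),\ \omega_2(B)-\varepsilon_2\omega_2(2B)\}>0,$$
*and there is a $(2/\delta)^{C(n)}$-regular set $\Sigma$ such that $Y=\Sigma\cap\partial\Omega_1\cap\partial\Omega_2\cap B$ satisfies*
$$\omega_1(Y)\ge\delta/2,\qquad\omega_2(Y)\ge\delta/2,\qquad\mathcal H^n(Y)\ge(\delta/2)^{C(n)}\ell^n.$$

The condition on $\varepsilon_2$ cannot be weakened, since (1.1) is vacuous when it fails.

Under the hypotheses of [AMT2], we have $\omega_i(B)\ge c$ by Bourgain's estimate [AMT2, Lemma 2.1], and $\ell=|x_1-x_2|$. If $x_1$ is a corkscrew point, then $\ell\ge c\,r(B)$. So Corollary 2 contains [AMT2, Theorem 1.1].

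**Corollary 3.** *There are $\delta_0,C>0$, depending only on $n$, such that the following holds for any two disjoint domains. There is an $n$-rectifiable set $R$ such that $\omega_1\perp\omega_2$ outside $R$, $\omega_i|_R=k_i\mathcal H^n|_R$ with $k_i>0$, and*
$$\int_Rk_1^{\,p}\,k_2^{\,q}\,d\mathcal H^n\le C\ell^{\,n(1-p-q)}\qquad\text{whenever }\ |p-\tfrac12|,\ |q-\tfrac12|\le\delta_0 .$$

The existence of $R$ is the theorem of [AMTV], which we reprove. The new part is the estimate, in particular for $p+q<1$. No bound on $\mathcal H^n(R)$ is assumed.

These results follow from a local theorem. A *pair* in an open set consists of two nonnegative subharmonic functions $u,v$ with $uv=0$ almost everywhere. For a pair we always write
$$\mu=\Delta u,\qquad\nu=\Delta v,\qquad\gamma=\sqrt{\mu\nu}.$$

**Theorem 4.** *Let $(u,v)$ be a pair in $B(0,2)$ with $u,v\le1$. Let $0<\varepsilon\le1/2$ and $M=\varepsilon^{-C(n)}$. Then there are an $M$-regular set $\Sigma$ and a compact set $E\subset\Sigma\cap\overline B(0,1)$ such that $\gamma(\overline B(0,1)\setminus E)\le\varepsilon$ and $\gamma|_E\le M\mathcal H^n|_E$.*

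We treat only the Laplacian, and we do not compute the exponent $C(n)$.

### Method

We follow the Hellinger sums $\sum\sqrt{\mu(P)\nu(P)}$ along finer and finer families of sets $P$. In each doubling ball we construct a Lipschitz disc and a stopping scale at which the sum has lost a fixed fraction. Iteration then gives geometric decay. The proof uses neither [NTV], nor [GT], nor a monotonicity formula.

Several ingredients are borrowed. The use of the almost harmonic function $u-v$ comes from the blow-up arguments of [KPT, AMT1, AMTV]. The disc is built by Lipschitz truncation, in the spirit of Acerbi and Fusco [AF]. The regularized stopping distance is a device of David and Semmes [DS]. We also use a Calderón–Zygmund decomposition and Widman's hole-filling trick. Hellinger sums as a test of singularity go back to Kakutani.

## 2. Preliminaries

Balls are open, and $r(B)$ is the radius of $B$. Constants $c,C>0$ depend only on $n$ unless stated otherwise. We use three standard results.

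**(T1) Densities** [Ma, Theorem 6.9]. Let $\sigma$ be a Radon measure. If $\limsup_{r\to0}r^{-n}\sigma(B(x,r))\le\lambda$ for all $x\in S$, then $\sigma(S)\le C\lambda\mathcal H^n(S)$. If this upper limit is at least $\lambda$ on $S$, then $\sigma(S)\ge c\lambda\mathcal H^n(S)$.

**(T2) Maximal inequality** [Ma, Theorem 2.19]. For finite Borel measures $\sigma,\sigma'$,
$$\sigma\{x:\sigma'(B(x,r))>\lambda\sigma(B(x,r))\text{ for some }r>0\}\le C\|\sigma'\|/\lambda.$$

**(T3) Riesz transforms on Lipschitz graphs.** For a finite signed measure $\sigma$, put
$$\mathcal R_*\sigma(y)=\sup_{t>0}\Big|\int_{|y-\xi|>t}\frac{y-\xi}{|y-\xi|^{n+1}}\,d\sigma(\xi)\Big|,\qquad\mathcal M\sigma(y)=\sup_{t>0}\frac{|\sigma|(B(y,t))}{t^n}.$$
For every Lipschitz disc $\Gamma$,
$$\mathcal H^n\{y\in\Gamma:\mathcal R_*\sigma(y)+\mathcal M\sigma(y)>\lambda\}\le C\|\sigma\|/\lambda.$$
This is the $L^2$ theorem of Coifman, McIntosh and Meyer [CMM], combined with Calderón–Zygmund theory; see [To1, Chapter 2] or [Ma, Chapter 20].

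For a pair $(u,v)$, a Borel set $S$ and a ball $B$, define
$$H(S)=\sqrt{\mu(S)\nu(S)},\qquad\Theta(B)=\frac{H(B)}{r(B)^n},\qquad a(B)=\frac{\sup_Bu}{r(B)},\qquad b(B)=\frac{\sup_Bv}{r(B)}.$$
By Cauchy–Schwarz, $\gamma(S)\le H(S)$. For the same reason, if the sets $S_j\subset S$ have overlap at most $N$, then
$$\sum_jH(S_j)\le N\,H(S).\tag{2.1}$$

**Lemma 5.** *Let $B$ have radius $r$. The following estimates, and those with $u$ and $v$ exchanged, hold whenever the pair is defined near the closures of the balls involved:*
$$\mu(B)\le Cr^{-2}\int_{\frac32B}u\le Cr^na(2B),\tag{2.2}$$
$$a(2B)\,b(B)\le Cr^{-n}\mu(4B)\,b(2B),\tag{2.3}$$
$$a(B)\,b(B)\le C\,\Theta(4B)^2.\tag{2.4}$$

*Proof.* For (2.2), test $\Delta u$ against a cutoff function.

Let $\zeta_u=|\{u=0\}\cap2B|/|2B|$, and define $\zeta_v$ likewise. The Riesz decomposition in $4B$ gives $u=h-p$, where $h\ge u$ is harmonic and $p$ is the Green potential of $\mu|_{4B}$. We have $\int_{4B}p\le Cr^2\mu(4B)$. On $\{u=0\}\cap2B$, Harnack's inequality gives $p=h\ge c\sup_{2B}u$. Hence
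$$\zeta_u\,a(2B)\le Cr^{-n}\mu(4B).\tag{2.5}$$
Since $v=0$ almost everywhere on $\{u>0\}$, the sub-mean value inequality gives $b(B)\le C\zeta_ub(2B)$. This and (2.5) prove (2.3).

Finally, $\zeta_u+\zeta_v\ge1$, so to prove (2.4) we may assume $\zeta_v\ge1/2$. Then (2.5) for $v$ gives $b(2B)\le Cr^{-n}\nu(4B)$. Insert this in (2.3). ∎

**Lemma 6.** *Let $h$ be harmonic in $B(0,6)$, with $\int_{B(0,6)}|h|\le L$ and $\int_{B(0,3)}h^\pm\ge1/L$. Then $h$ has a zero $z\in B(0,4)$ with $|\nabla h(z)|\ge c(n,L)$.*

*Proof.* These functions form a compact family in $C^1_{\rm loc}$. Each member has a zero in $B(0,3)$, and within distance $1/4$ of that zero there is a point where $h>0$. The largest ball about this point on which $h>0$ touches $\{h=0\}$ at some $z\in B(0,4)$. By Hopf's lemma, $\nabla h(z)\ne0$. Such a zero persists under small $C^1$ perturbations, so compactness gives a uniform bound. ∎

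For $g\in L^1_{\rm loc}$, let $g_{y,t}$ be the average of $g$ over $B(y,t)$, and set
$$\operatorname{osc}(g;y,t)=t^{-1}\operatorname{avg}_{B(y,t)}|g-g_{y,t}|.$$
This is a seminorm in $g$. Let $\Phi$ be the fundamental solution of $\Delta$. For a compactly supported finite signed measure $\sigma$, write $U\sigma=\Phi*\sigma$, so that $\Delta U\sigma=\sigma$.

**Lemma 7.** *(a) For every Lipschitz disc $\Gamma$,*
$$\mathcal H^n\{y\in\Gamma:\sup_{t>0}\operatorname{osc}(U\sigma;y,t)>\lambda\}\le C\|\sigma\|/\lambda.$$

*(b) Suppose $\sigma$ has total mass zero and is supported in $\overline B(p,d)$. Then $\int_{B(y,t)}|U\sigma|\le Ctd\|\sigma\|$ for every ball $B(y,t)$. If $t+|y-p|\ge8d$, then also*
$$\operatorname{osc}(U\sigma;y,t)\le\frac{Cd\,\|\sigma\|}{(t+|y-p|)^{n+1}}.$$

*Proof.* We use $|\nabla^2\Phi(x)|\le C|x|^{-n-1}$, and $\int_{B(y,t)}|\nabla\Phi(x-\xi)|\,dx\le Ct$ for all $\xi$.

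(a) By Poincaré's inequality, $\operatorname{osc}(U\sigma;y,t)\le C\operatorname{avg}_{B(y,t)}|\nabla U\sigma|$. The part of $\sigma$ in $\overline B(y,2t)$ contributes at most $C\mathcal M\sigma(y)$ to this average. The gradient of the potential of the remaining part is at most $C\mathcal R_*\sigma(y)$ at $y$, and it varies by at most $C\mathcal M\sigma(y)$ over $B(y,t)$. Apply (T3).

(b) Write $U\sigma(x)=\int(\Phi(x-\xi)-\Phi(x-p))\,d\sigma(\xi)$, and integrate $\nabla\Phi$ along segments. This gives the first estimate, which implies the second when $t\ge|y-p|/4$. If $t<|y-p|/4$, then $d\le|y-p|/4$, so $|\nabla U\sigma|\le Cd\|\sigma\|\,|y-p|^{-n-1}$ on $B(y,t)$. This gives the second estimate in the remaining case. ∎

## 3. The main lemma

**Lemma 8.** *For every $A\ge1$ there are $\eta\in(0,1)$ and $c,C>0$, depending only on $n$ and $A$, with the following property. Let $B$ be a ball of radius $r$. Let $(u,v)$ be a pair near $\overline{100B}$ with*
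$$0<H(100B)\le A\,H(2B).$$
*Then there are a Lipschitz disc $\Gamma\subset5B$ of radius at least $cr$ and a $1$-Lipschitz function $\rho\ge\operatorname{dist}(\cdot,\Gamma)$ on $\mathbb R^{n+1}$ satisfying (i)–(iii).*

**(i)** *Let $Q$ be a Borel set with $7B\subset Q\subset100B$. Let $P_1,P_2,\dots$ be finitely many disjoint nonempty Borel subsets of $Q$ such that $\rho>0$ on $P_j$ and $\operatorname{diam}P_j\le\eta\inf_{P_j}\rho$. Then*
$$\sum_jH(P_j)\le(1-\eta)H(Q).$$

**(ii)** *If $x\in7B$, $t>0$ and $\rho(x)\le t\le2r$, then $\Theta(B(x,t))\le C\,\Theta(2B)$.*

**(iii)** *Let $0<\kappa<1$. Let $y_j\in7B$ be points with $\rho_j:=\rho(y_j)>0$ such that the balls $B(y_j,\kappa\rho_j)$ are disjoint. Then*
$$\sum_j\rho_j^n\,\Theta\big(B(y_j,\rho_j/128)\big)^{1/2}\le C(n,A,\kappa)\,r^n\,\Theta(2B)^{1/2}.$$

*Proof.* We choose small parameters $\alpha,s,\beta,\eta$ in this order. The constants $C_0,C_1$ depend only on $n$. Other constants may depend on $n,A,\alpha,s,\beta$, but not on $\eta$.

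**Step 1: normalization.** We may assume $B=B(0,1)$. The statement is unchanged if $u$ and $v$ are multiplied by two positive constants. Let $\varphi=(1-\operatorname{dist}(\cdot,6B))^+$, and normalize so that
$$\int\varphi\,d\mu=\int\varphi\,d\nu=1.$$
The hypothesis implies $\mu(100B)\le A^2\mu(2B)$. Therefore
$$A^{-2}\le\mu(2B)\le1\le\mu(7B)\le\mu(100B)\le A^2,$$
and the same holds for $\nu$. In particular $\Theta(2B)\ge c$.

By (2.2), $\int_{3B}u\ge c$ and $\int_{3B}v\ge c$. By (2.4), $\sup_{25B}u\cdot\sup_{25B}v\le C$. Hence
$$u,v\le C\quad\text{on }25B.\tag{3.1}$$

Put
$$f=u-v,\qquad\tau=\varphi\,(\mu-\nu),\qquad w=U\tau.$$
Then $f^+=u$ and $f^-=v$ almost everywhere. In $6B$, the function $f-w$ agrees almost everywhere with a harmonic function $h$.

If $\|w\|_{L^1(6B)}>\beta$, let $\Gamma$ be a flat disc of radius $1$ centered at $0$, and let $\rho(x)=1+|x|$. Then (ii) and (iii) are immediate, and (i) is proved in Step 5. In Steps 2–4 we assume
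$$\|w\|_{L^1(6B)}\le\beta.\tag{3.2}$$

**Step 2: construction of $\Gamma$ and $\rho$.** For all small $\beta$, Lemma 6 applies to $h$ with a constant depending only on $n$ and $A$. It gives $z\in4B$ with $h(z)=0$ and $\nabla h(z)=me$, where $|e|=1$. The numbers $m$, $1/m$ and $\sup_{5B}|\nabla^2h|$ are bounded in terms of $n$ and $A$. Write
$$g(x)=\frac{f(x)}m-(x-z)\cdot e=g_0(x)+\frac{w(x)}m,\qquad g_0(x)=\frac{h(x)}m-(x-z)\cdot e.$$
Choose $s=s(n,A,\alpha)\le1/20$ so that $|\nabla g_0|\le\alpha/4$ on $B(z,14s)$. Then
$$\operatorname{osc}(g_0;y,t)\le\alpha/2\qquad\text{for }y\in B(z,2s),\ 0<t\le12s.\tag{3.3}$$

Call $(y,t)\in B(z,2s)\times(0,s]$ *tame* if $\operatorname{osc}(g;y,t')\le\alpha$ for all $t'\in[t,12s]$. By (3.2) and (3.3), we can fix $\beta$ so small that $(y,s)$ is tame for every $y\in B(z,2s)$, and $|g_{z,s}|\le\alpha s$.

If $(y,t)$ and $(y',t')$ are tame, then
$$|g_{y,t}-g_{y',t'}|\le L\,(|y-y'|+t+t'),\qquad L:=C_0\alpha,\tag{3.4}$$
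with $C_0\ge1$. To see this, put $D=|y-y'|+t+t'\le6s$. Telescoping over dyadic radii bounds $|g_{y,t}-g_{y,2D}|$ and $|g_{y',t'}-g_{y',D}|$ by a dimensional multiple of $\alpha D$. The same bound holds for $|g_{y',D}-g_{y,2D}|$, because $B(y',D)\subset B(y,2D)$.

We require $L\le1/10$. Define
$$\tilde g(x)=\inf\{g_{y,t}+L(|x-y|+t):(y,t)\text{ tame}\}.$$
By (3.4), $\tilde g$ is finite and $L$-Lipschitz on $\mathbb R^{n+1}$, and
$$|\tilde g(y)-g_{y,t}|\le Lt\qquad\text{for all tame }(y,t).\tag{3.5}$$
In particular $|\tilde g(z)|\le2Ls$.

Let $F(x)=(x-z)\cdot e+\tilde g(x)$. This function is $2$-Lipschitz, and it increases with slope at least $9/10$ in the direction $e$. So $\Gamma_\infty=\{F=0\}$ is the graph of a $\frac19$-Lipschitz function over the hyperplane $z+e^\perp$, and
$$\operatorname{dist}(x,\Gamma_\infty)\le2|F(x)|.\tag{3.6}$$
Let $\Gamma$ be the part of $\Gamma_\infty$ over the closed disc with center $z$ and radius $s$. Its height over that disc is at most $s/3$, so $\Gamma\subset B(z,2s)\subset5B$. Define
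$$\rho(x)=\inf\{|x-y|+t:\ y\in\Gamma,\ (y,t)\text{ tame}\}.$$
This function is $1$-Lipschitz, and $\operatorname{dist}(x,\Gamma)\le\rho(x)\le\operatorname{dist}(x,\Gamma)+s$.

**Step 3: the pair above the stopping scale.** Suppose $t>0$ and $\rho(x)\le t\le s/3$. Then there is $y\in\Gamma$ such that $|x-y|\le2t$ and $(y,3t)$ is tame. We have $B(x,t)\subset B(y,3t)$, $F(y)=0$ and $f/m-F=g-\tilde g$. So tameness and (3.5) give
$$\operatorname{avg}_{B(x,t)}|f/m-F|\le C_1\alpha t,\qquad\sup_{B(x,t)}|F|\le6t.\tag{3.7}$$
Our second and last requirement on $\alpha$ is $64^{n+1}C_1\alpha\le1/32$.

We draw two consequences. First,
$$\sup_{B(x,t)}(u+v)\le Ct\qquad\text{if }x\in7B,\ t>0,\ \rho(x)\le t\le4.\tag{3.8}$$
For $t\le s/6$, use (3.7) at radius $2t$, the identity $|f|=u+v$ almost everywhere, and the sub-mean value inequality. For $t>s/6$, use (3.1).

Second, if $t>0$, $\rho(x)\le t\le s/3$ and $|\xi-x|\le t/2$, then
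$$F(\xi)\ge\tfrac t8\ \Rightarrow\ a\big(B(\xi,\tfrac t{64})\big)\ge c,\qquad F(\xi)\le-\tfrac t8\ \Rightarrow\ b\big(B(\xi,\tfrac t{64})\big)\ge c.\tag{3.9}$$
Indeed, in the first case $F\ge t/16$ on $B(\xi,t/64)$. By (3.7), the average of $f/m$ over this ball is at least $t/32$. The second case is symmetric.

**Step 4: proof of (ii) and (iii).** Property (ii) follows from (3.8) and (2.2).

For (iii), let constants depend also on $\kappa$. Put $B_j=B(y_j,\rho_j/64)$. We must bound $\sum\rho_j^n\Theta(\frac12B_j)^{1/2}$. Since $\rho$ is $1$-Lipschitz, the disjointness hypothesis implies that the balls $32B_j=B(y_j,\rho_j/2)$ have bounded overlap.

There are boundedly many $j$ with $\rho_j>s/3$, and each contributes at most $C$. For the other $j$, (3.8) gives $u+v\le C\rho_j$ on $64B_j$, and hence $\Theta(\frac12B_j)\le C$. We split these indices into two classes.

If $\operatorname{dist}(y_j,\Gamma_\infty)\le\rho_j/4$, then $\rho_j^n\le C\mathcal H^n(\Gamma_\infty\cap32B_j)$. These indices contribute at most $C\mathcal H^n(\Gamma_\infty\cap8B)\le C$ in total.

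Otherwise $|F(y_j)|\ge\rho_j/8$ by (3.6). Suppose $F(y_j)>0$. Then $a(B_j)\ge c$ by (3.9). Apply (2.3) successively to $B_j$, $2B_j$, $4B_j$ and $8B_j$. Since $b(16B_j)\le C$, this gives
$$b(B_j)\le C\big(\rho_j^{-n}\mu(32B_j)\big)^4.$$
By (2.2) and $a(B_j)\le C$,
$$\rho_j^n\,\Theta(\tfrac12B_j)^{1/2}\le C\rho_j^n\big(a(B_j)b(B_j)\big)^{1/4}\le C\mu(32B_j).$$
If $F(y_j)<0$, the same bound holds with $\nu$ in place of $\mu$. These indices contribute at most $C(\mu+\nu)(8B)\le C$ in total. This proves (iii).

**Step 5: proof of (i).** We no longer assume (3.2). Let $\eta\le1/16$, and suppose that $\sum_jH(P_j)>(1-\eta)H(Q)$. We derive a contradiction for small $\eta$.

Put $P_*=Q\setminus\bigcup_jP_j$, $\hat\mu=\mu/\mu(Q)$ and $\hat\nu=\nu/\nu(Q)$. Note that $\mu(Q),\nu(Q)\in[1,A^2]$. Our assumption says that
$$\sum_j\Big(\sqrt{\hat\mu(P_j)}-\sqrt{\hat\nu(P_j)}\Big)^2+\hat\mu(P_*)+\hat\nu(P_*)<2\eta.$$
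By Cauchy–Schwarz, $\sum_j|\hat\mu(P_j)-\hat\nu(P_j)|\le3\sqrt\eta$. Since $\varphi$ is $1$-Lipschitz and $\operatorname{diam}P_j\le C\eta$, it follows that
$$\sum_j\Big|\int_{P_j}\varphi\,d(\hat\mu-\hat\nu)\Big|\le C\sqrt\eta.$$
Adding the contribution of $P_*$ and using the normalization, we get $|\mu(Q)^{-1}-\nu(Q)^{-1}|\le C\sqrt\eta$. Consequently,
$$\sum_j|\tau(P_j)|+(\mu+\nu)(P_*)\le C\sqrt\eta.\tag{3.10}$$

Choose points $p_j\in P_j$. Decompose $\tau=\sigma+\sum_j\tau_j$, where
$$\sigma=\tau|_{P_*}+\sum_j\tau(P_j)\delta_{p_j},\qquad\tau_j=\tau|_{P_j}-\tau(P_j)\delta_{p_j}.$$
Then $\|\sigma\|\le C\sqrt\eta$ and $\sum_j\|\tau_j\|\le4$. Each $\tau_j$ has total mass zero and is supported in $\overline B(p_j,\eta\rho(p_j))$.

By the local integrability of $\Phi$ and Lemma 7(b), $\|w\|_{L^1(6B)}\le C\sqrt\eta$. So for small $\eta$, (3.2) holds, and $\Gamma,\rho$ are the objects constructed in Step 2.

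Let $y\in\Gamma$ with $\rho(y)>0$. Then $\rho(y)\le s$, and $(y,\rho(y)/2)$ is not tame. By (3.3), there is $t\ge\rho(y)/2$ with $\operatorname{osc}(w;y,t)>m\alpha/2$. For every $j$ we have $\rho(p_j)\le2t+|y-p_j|$. Thus Lemma 7(b) applies to $\tau_j$ with $d=\eta\rho(p_j)$, and it yields
$$\frac{m\alpha}2<\sup_{t>0}\operatorname{osc}(U\sigma;y,t)+C\eta\sum_j\frac{\rho(p_j)\,\|\tau_j\|}{(\rho(p_j)+|y-p_j|)^{n+1}}.$$
The integral of the last sum over $\Gamma$ with respect to $\mathcal H^n$ is at most $C\sum_j\|\tau_j\|\le C$. By Lemma 7(a) and Chebyshev's inequality,
$$\mathcal H^n(\Gamma\cap\{\rho>0\})\le C\sqrt\eta.$$
Since $\mathcal H^n(\Gamma)\ge cs^n$, the set $Z=\{\rho=0\}\subset\Gamma$ satisfies $\mathcal H^n(Z)\ge c$ for small $\eta$.

Let $x\in Z$ and $0<t\le s/3$. Since $F(x)=0$, we can apply (3.9) at $\xi=x\pm te/2$. This gives $a(B(x,t))\ge c$ and $b(B(x,t))\ge c$. By (2.4),
$$(\mu+\nu)(B(x,4t))\ge H(B(x,4t))\ge ct^n.$$
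So $(\mu+\nu)(Z)\ge c$ by (T1). But $Z\subset P_*$, because $\rho>0$ on each $P_j$. This contradicts (3.10) for small $\eta$. ∎

## 4. Proof of Theorem 4

Let $K=\overline B(0,1)$. By (2.2), $H(B(0,5/4))\le C$.

### 4.1. Generations of balls

We construct $10^{-3}$-Lipschitz functions $d_0\ge d_1\ge\dots\ge0$ on $\mathbb R^{n+1}$, starting with $d_0\equiv10^{-3}$.

Suppose $d_k$ is given. By the $5r$-covering theorem, there is a countable family $\mathcal B_k$ of balls $B(x,d_k(x))$, with $x\in K$ and $d_k(x)>0$, that covers $K\cap\{d_k>0\}$ and for which the balls $\frac15B$ are disjoint. For $B\in\mathcal B_k$ we have $\overline{100B}\subset B(0,5/4)$, and
$$|d_k-r(B)|\le r(B)/10\quad\text{on }100B.$$
So there is $N=N(n)$ such that each $100B$ meets at most $N$ of the balls $100B'$, $B'\in\mathcal B_k$, counting itself. In particular, $\mathcal B_k$ splits into $N$ subfamilies, in each of which the balls $100B$ are disjoint.

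Fix $A=2N^2$, and let $\eta$ be given by Lemma 8. Call $B\in\mathcal B_k$ *good* if $0<H(100B)\le AH(2B)$. For good $B$, let $\Gamma_B,\rho_B$ be given by Lemma 8. For the other balls, let $\Gamma_B$ be a flat disc with the same center and radius as $B$. Define
$$\tilde d_k=\min\Big\{d_k,\ \inf_{B\in\mathcal B_k\text{ good}}\rho_B\Big\},\qquad d_{k+1}=\kappa\,\tilde d_k,\qquad\kappa=\frac\eta{12800}.$$
The function $\tilde d_k$ is $1$-Lipschitz, so the construction continues. The constants $A,\eta,\kappa$ depend only on $n$.

If $B\in\mathcal B_k$ is good and has center $x_B$, then
$$\rho_B(x)\ge|x-x_B|-5r(B),\qquad d_k(x)\le r(B)+10^{-3}|x-x_B|.$$
So $\rho_B(x)<d_k(x)$ forces $x\in7B$, and this happens for at most $N$ balls. Thus, for every $x$,
$$\tilde d_k(x)=d_k(x),\quad\text{or}\quad\tilde d_k(x)=\rho_B(x)\ \text{ for a good }B\in\mathcal B_k\text{ with }x\in7B.\tag{4.1}$$

The center of each $B'\in\mathcal B_{k+1}$ lies in some $B\in\mathcal B_k$. Choose one such $B$ and call it the *parent* of $B'$. Then $100B'\subset2B$.

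### 4.2. Three estimates

Define
$$S_k=\sum_{B\in\mathcal B_k}H(100B),\qquad T_k=\sum_{B\in\mathcal B_k}r(B)^n\,\Theta(100B)^{1/2},$$
$$W_k=\sup\{\Theta(B(x,t)):x\in K,\ t>0,\ d_k(x)\le t\le1/10\}.$$

**Lemma 9.** *There are $\theta<1$ and $C_2\ge2$, depending only on $n$, such that*
$$S_k\le C\theta^k,\qquad T_k\le C_2^{k+1},\qquad W_k\le C_2^{k+1}.$$

*Proof.* **Decay of $S_k$.** Call a finite disjoint family of nonempty Borel sets *$k$-admissible* if each member is contained in $100B$ for some $B\in\mathcal B_k$. Let $V_k$ be the supremum of $\sum_PH(P)$ over such families. By (2.1) and the splitting into $N$ subfamilies,
$$V_k\le S_k\le NV_k,\qquad V_k\le C.$$
Put $D_k=\sum_{B\in\mathcal B_k\text{ good}}H(2B)$. A ball that is not good satisfies $H(2B)\le H(100B)/A$. Grouping the balls of $\mathcal B_{k+1}$ by parent and using (2.1), we get
$$V_{k+1}\le S_{k+1}\le N\sum_{B\in\mathcal B_k}H(2B)\le\frac NAS_k+ND_k\le\frac12V_k+ND_k.\tag{4.2}$$

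We claim that
$$V_{k+1}+\frac\eta ND_k\le V_k.\tag{4.3}$$
Let $\mathcal P$ be $(k+1)$-admissible. Each $P\in\mathcal P$ lies in a ball $B(x',\eta\tilde d_k(x')/128)$. Hence $\tilde d_k>0$ on $P$, and
$$\operatorname{diam}P\le\eta\inf_P\tilde d_k.$$
Let $\mathcal G$ be a finite family of good balls of $\mathcal B_k$ for which the balls $100B$ are disjoint. For $B\in\mathcal G$, let $Q_B$ be the union of $7B$ and all $P\in\mathcal P$ that meet $7B$. These $P$ have diameter less than $2r(B)$, so $Q_B\subset9B$. Since $\tilde d_k\le\rho_B$, Lemma 8(i) gives
$$\sum_{P\cap7B\ne\emptyset}H(P)\le H(Q_B)-\eta H(2B).$$
The sets $Q_B$, together with those $P$ that meet no $7B$ with $B\in\mathcal G$, form a $k$-admissible family. Therefore
$$\sum_{P\in\mathcal P}H(P)+\eta\sum_{B\in\mathcal G}H(2B)\le V_k.$$
Taking suprema over $\mathcal P$ and $\mathcal G$ proves (4.3).

By (4.2) and (4.3),
$$V_{k+1}\le\tfrac12V_k+\frac{N^2}\eta(V_k-V_{k+1}).$$
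So $V_{k+1}\le\theta V_k$ with $\theta=(N^2+\eta/2)/(N^2+\eta)<1$. Hence $S_k\le C\theta^k$.

**Growth of $T_k$.** Clearly $T_0\le C$. Apply (4.1) at the center $x'$ of each $B'\in\mathcal B_{k+1}$.

In the first alternative, $B'$ has radius comparable to that of its parent $B$. Each $B$ has boundedly many such children, and they satisfy $\Theta(100B')\le C\Theta(100B)$. These balls contribute at most $CT_k$ to $T_{k+1}$.

In the second alternative, $x'\in7B$ and $r(B')=\kappa\rho_B(x')$ for a good ball $B$. Then $100B'\subset B(x',\rho_B(x')/128)$, and these two balls have comparable radii. For fixed $B$, apply Lemma 8(iii) with $\kappa/5$ in place of $\kappa$. It shows that these $B'$ contribute at most $Cr(B)^n\Theta(100B)^{1/2}$.

Hence $T_{k+1}\le CT_k$.

**Growth of $W_k$.** Clearly $W_0\le C$. Let $x\in K$ and $t>0$ with $d_{k+1}(x)\le t<d_k(x)$. Put $t'=\max\{t,\tilde d_k(x)\}$. Then $t\le t'\le t/\kappa$ and $t'\le d_k(x)$.

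In the first alternative of (4.1), $\Theta(B(x,t'))\le W_k$. In the second, $\rho_B(x)\le t'\le2r(B)$, so Lemma 8(ii) gives $\Theta(B(x,t'))\le C\Theta(2B)\le CW_k$. In both cases $\Theta(B(x,t))\le CW_k$. Hence $W_{k+1}\le CW_k$. ∎

### 4.3. The set $E$

Fix an integer $J\ge1$, and put $\lambda=(4C_2)^{-2J}$. Call a ball $B\in\mathcal B_k$, $k<J$, *light* if $\Theta(100B)<\lambda$. Then
$$\sum_{B\text{ light}}H(100B)\le C\lambda^{1/2}\sum_{k<J}T_k\le C2^{-J}.$$
Define the compact set
$$E=\big(K\cap\{d_J=0\}\big)\setminus\bigcup_{B\text{ light}}100B.$$
Since $\gamma\le H$ and $\mathcal B_J$ covers $K\cap\{d_J>0\}$,
$$\gamma(K\setminus E)\le S_J+C2^{-J}\le C(\theta^J+2^{-J}).\tag{4.4}$$
The bounds on $W_J$ and on $H(B(0,5/4))$ give
$$H\big(B(x,t)\cap B(0,5/4)\big)\le C^Jt^n\qquad\text{for }x\in E,\ t>0.\tag{4.5}$$
By (T1), $\gamma|_E\le C^J\mathcal H^n|_E$.

### 4.4. The set $\Sigma$

Let $\mathcal F_k=\{B\in\mathcal B_k:7B\cap E\ne\emptyset\}$ for $k<J$. None of these balls is light. Fix a hyperplane $\Pi$ through $0$, and set
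$$\Sigma=\Pi\cup\bigcup_{k<J}\ \bigcup_{B\in\mathcal F_k}\Gamma_B.$$

**$\Sigma$ contains $E$ and is closed.** Given $x\in E$, choose $k<J$ with $d_k(x)>0=d_{k+1}(x)$. By (4.1), $\rho_B(x)=0$ for some good $B\in\mathcal F_k$, so $x\in\Gamma_B$.

Only finitely many balls in $\bigcup_{k<J}\mathcal F_k$ have radius above any given positive number. So a limit point of $\Sigma$ lies in $\Pi$, in one of the discs, or in $E$. Hence $\Sigma$ is closed.

**Property (R1).** Fix a ball $B(y,t)$ and $k<J$. Consider the balls $B\in\mathcal F_k$ for which $\Gamma_B$ meets $B(y,t)$.

Those with $r(B)\ge t$ satisfy $y\in100B$. There are at most $N$ of them, and each disc contributes at most $Ct^n$.

If there is one with $r(B)<t$, then there is $x\in E$ with $|x-y|\le13t$. Every such ball with $r(B)<t$ then satisfies $100B\subset B(x,120t)$. Since these balls are not light, (2.1) and (4.5) give
$$\sum\mathcal H^n(\Gamma_B)\le C\sum r(B)^n\le C\lambda^{-1}\sum H(100B)\le C^Jt^n.$$
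Summing over $k<J$ and adding $\Pi$ proves (R1) with constant $C^J$.

**Property (R2).** The constants in this paragraph do not depend on $J$. If $\Gamma$ is a Lipschitz disc of radius $R$, $y\in\Gamma$ and $t\le R$, then $\Gamma\cap B(y,t)$ contains a Lipschitz disc of radius $t/4$.

First let $x\in E$ and $t>0$. We claim that $\Sigma$ contains a Lipschitz disc of radius at least $ct$ whose distance from $x$ is at most $Ct$. If $t\ge10^{-3}$, use $\Pi$. Otherwise choose $k<J$ with $d_{k+1}(x)\le t<d_k(x)$, and apply (4.1).

* In the first alternative, take $B\in\mathcal B_k$ containing $x$. Then $\operatorname{dist}(x,\Gamma_B)\le6r(B)\le Ct$.
* In the second, take the ball $B$ in (4.1). Then $\operatorname{dist}(x,\Gamma_B)\le\rho_B(x)\le t/\kappa$.

In both cases $B\in\mathcal F_k$ and $r(B)\ge t/2$, which proves the claim. Applying the claim with a small multiple of $t$ and passing to a subdisc, we see that $\Sigma\cap B(x,t)$ contains a Lipschitz disc of radius $ct$.

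Now let $y\in\Gamma_B$ with $B\in\mathcal F_k$. If $t\le24r(B)$, use a subdisc of $\Gamma_B$. If $t>24r(B)$, then $B(y,t)\supset B(x,t/2)$ for any $x\in7B\cap E$, and the previous case applies. Points of $\Pi$ are immediate. This proves (R2) and fixes $c_*(n)$.

Finally, choose $J\le C\log(1/\varepsilon)$ so that the right side of (4.4) is at most $\varepsilon$. Then $C^J\le\varepsilon^{-C'}$. This proves Theorem 4. ∎

## 5. Harmonic measure

### Proof of Theorem 1

By symmetry and scaling, assume $\operatorname{diam}\Omega_1\le\operatorname{diam}\Omega_2$, $x_1=0$ and $\ell=1$. Then $|x_2|\ge1$. Moreover, either $|x_2|=1$, or $n=1$ and $\Omega_1\subset\overline B(0,1)$. Write $\gamma=\sqrt{\omega_1\omega_2}$.

Each $\Omega_i$ has a Green function, since its complement contains a ball. Let $G_i$ be the Green function with pole $x_i$, extended by zero. In the sense of distributions,
$$\Delta G_i=\omega_i-\delta_{x_i}.$$
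This standard identity follows from Green's formula and exhaustion by smooth bounded domains. After modification on a null set, $G_i$ is therefore subharmonic away from $x_i$. Thus $(G_1,G_2)$ is a pair in $\mathbb R^{n+1}\setminus\{x_1,x_2\}$.

**Step 1: size of the Green functions.** We claim that
$$G_i(x)\le C\big(1+|x|+|x-x_i|^{-n}\big).\tag{5.1}$$
For $n\ge2$ this follows from $G_i(x)\le C|x-x_i|^{1-n}$.

Let $n=1$. Since $\operatorname{diam}\Omega_i\ge1$, there is an arc $I_i\subset\Omega_i\cap\overline B(x_i,1/4)$ joining $x_i$ to $\partial B(x_i,1/4)$. So the complement of each domain contains a continuum $I\subset B(0,3)$ of diameter at least $1/4$. For $\Omega_2$ take $I=I_1$. For $\Omega_1$ take $I=I_2$ if $|x_2|=1$, and $I=\partial B(0,2)$ otherwise.

Fix $x\in\Omega_i\setminus\{x_i\}$, and put $d=\operatorname{dist}(x,I)\le|x|+3$. The map $y\mapsto1/(y-x)$ sends $I$ to a continuum $I'\subset\overline B(0,1/d)$ with $\operatorname{diam}I'\ge1/(8d(|x|+3))$. The logarithmic capacity of a continuum is at least a quarter of its diameter [Ra, §5.3]. Compare $G_i$ with the Green function of the complement of $I'$ with pole at infinity, written as an equilibrium potential. This gives
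$$2\pi G_i(x)\le\log\frac{|x-x_i|^{-1}+d^{-1}}{\operatorname{cap}I'}\le\log\Big(32(|x|+3)\Big(1+\frac{|x|+3}{|x-x_i|}\Big)\Big),$$
which implies (5.1).

**Step 2: the poles and infinity.** For $0<q\le1/100$, put
$$X=\overline B(0,1/q)\setminus\big(B(x_1,q)\cup B(x_2,q)\big).$$
We claim that
$$\gamma(\mathbb R^{n+1}\setminus X)\le Cq^c.\tag{5.2}$$

Let $\{i,j\}=\{1,2\}$. Then $G_j\le C$ on $B(x_i,1/4)$. This follows from (5.1), except when $i=2$ and $|x_2|>2$, in which case $G_1$ vanishes on that ball. If $n=1$, then $G_j$ vanishes on $I_i$, so the Beurling–Nevanlinna theorem [Ra, §4.5] gives $G_j\le Cq^{1/2}$ on $B(x_i,2q)$. In every dimension, (2.2) now yields
$$\omega_j(B(x_i,q))\le Cq^{n-1}\sup_{B(x_i,2q)}G_j\le Cq^{1/2}.$$
Hence $\gamma(B(x_i,q))\le Cq^{1/4}$.

To estimate the mass near infinity we may assume $|x_2|=1$, since otherwise $\omega_1$ is supported in $\overline B(0,1)$. For $R\ge2$, let $\pi_i(R)$ be the probability that Brownian motion from $x_i$ reaches $\partial B(0,R)$ before leaving $\Omega_i$. This is nonincreasing in $R$, and $\omega_i\{|x|>R\}\le\pi_i(R)$.

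One of the two domains omits at least half of the sphere $\partial B(0,2R)$. Brownian motion started on $\partial B(0,R)$ first hits that sphere in the omitted part with probability at least $c$. By the strong Markov property,
$$\pi_1(2R)\pi_2(2R)\le(1-c)\,\pi_1(R)\pi_2(R).$$
Thus $\gamma\{|x|>R\}\le CR^{-c}$, and (5.2) follows.

**Step 3: applying Theorem 4.** Choose $q=\varepsilon^C$ so that $\gamma(\mathbb R^{n+1}\setminus X)\le\varepsilon/4$. Cover $X$ by at most $Cq^{-2n-2}$ balls $B(y,q/4)$ with $y\in X$. On each $B(y,q/2)$, $(G_1,G_2)$ is a pair bounded by $Cq^{-n}$, by (5.1).

Rescale each of these pairs, and apply Theorem 4 with a sufficiently large dimensional power of $\varepsilon$ as the error. Rescaling changes the bounds only by fixed powers of $q$. Taking unions, we obtain $M_0\le\varepsilon^{-C}$, an $M_0$-regular set $\Sigma$, and a compact set $E_0\subset\Sigma\cap B(0,2/q)$ such that
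$$\gamma(\mathbb R^{n+1}\setminus E_0)\le\varepsilon/2,\qquad\gamma|_{E_0}\le M_0\mathcal H^n|_{E_0}.$$

**Step 4: densities.** Let $\sigma=\mathcal H^n|_{\Sigma\cap B(0,3/q)}$. Then $\|\sigma\|\le\varepsilon^{-C}$, and
$$cr^n\le\sigma(B(x,r))\le M_0r^n\qquad\text{for }x\in E_0,\ 0<r\le1.$$
For $T>1$, define the Borel sets
$$X_i=\{x\in E_0:\sigma(B(x,r))>T\omega_i(B(x,r))\text{ for some }r\},$$
$$Y_i=\{x\in E_0:\omega_i(B(x,r))>T\sigma(B(x,r))\text{ for some }r\}.$$
By (T2),
$$\gamma(X_i)\le\omega_i(X_i)^{1/2}\le(C\|\sigma\|/T)^{1/2},\qquad\gamma(Y_i)\le M_0\sigma(Y_i)\le CM_0/T.$$
Choose $T=\varepsilon^{-C}$ so that each of these four numbers is at most $\varepsilon/8$. Put $E=E_0\setminus(X_1\cup X_2\cup Y_1\cup Y_2)$.

Then (a) and (b) hold with $M=\varepsilon^{-C}$. Property (c) follows from (b) and (T1), after increasing $C$. By (b), $E\subset\operatorname{supp}\omega_i\subset\partial\Omega_i$ for $i=1,2$. ∎

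### Proof of Corollary 2

If $\omega_1(B)=0$, then (1.1) with $S=B$ contradicts $\varepsilon_2\omega_2(2B)<\omega_2(B)$. So $\delta>0$.

By the Hahn decomposition, there is a Borel set $S\subset B$ with
$$(\omega_1\wedge\omega_2)(B)=\omega_1(S)+\omega_2(B\setminus S).$$
By (1.1), either $\omega_1(S)>\varepsilon_1\omega_1(B)$, or $\omega_2(B\setminus S)\ge\omega_2(B)-\varepsilon_2\omega_2(2B)$. Thus $(\omega_1\wedge\omega_2)(B)\ge\delta$.

Apply Theorem 1 with $\varepsilon=\delta/2$. By (a), $(\omega_1\wedge\omega_2)(E\cap B)\ge\delta/2$. By (c), $\mathcal H^n(E\cap B)\ge M^{-1}\ell^n\delta/2$. ∎

### Proof of Corollary 3

By scaling, assume $\ell=1$. For $j\ge1$, let $E_j$ be the set given by Theorem 1 with $\varepsilon=2^{-j}$, and put $R=\bigcup_jE_j$. Then $R$ is rectifiable and carries $\gamma=\sqrt{\omega_1\omega_2}$, so $\omega_1\perp\omega_2$ outside $R$. By (c), $\omega_i|_R=k_i\mathcal H^n|_R$, with $2^{-Cj}\le k_i\le2^{Cj}$ almost everywhere on $E_j$.

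The sets $R_j=E_j\setminus\bigcup_{j'<j}E_{j'}$ partition $R$ and satisfy $\gamma(R_j)\le2^{1-j}$. Hence
$$\int_Rk_1^pk_2^q\,d\mathcal H^n=\sum_j\int_{R_j}k_1^{p-1/2}k_2^{q-1/2}\,d\gamma\le\sum_j2^{2C\delta_0j}\,2^{1-j}.$$
This converges for $\delta_0=1/(4C)$. ∎

## 6. The polynomial rate is optimal

**Proposition 10.** *For every $M\ge2$ there are disjoint domains and poles such that*
$$(\omega_1\wedge\omega_2)(\mathbb R^{n+1}\setminus\Sigma)\ge M^{-C(n)}$$
*for every closed set $\Sigma$ satisfying (R1).*

*Proof.* Let $D_j\subset\mathbb R^2$ be the $j$-th open polygon in the construction of the von Koch snowflake. It has $3\cdot4^j$ sides of length $3^{-j}$. These polygons are uniform quasidiscs, so they and their exteriors are NTA domains with constants independent of $j$. Let $\Omega_1=D_j\times\mathbb R^{n-1}$, let $\Omega_2$ be its exterior, and fix poles independent of $j$ and away from all the boundaries.

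Let $Y$ be the product of the union of the middle thirds of the sides with $[0,1]^{n-1}$. It lies in a fixed ball, and $\mathcal H^n(Y)=(4/3)^j$. Near each point of $Y$ the boundary is flat, and each domain contains a tangent ball of radius $c3^{-j}$. The center of that ball is joined to the pole by a Harnack chain of length at most $Cj$. By Harnack's inequality and Hopf's barrier, both Poisson kernels are at least $C^{-j}$ on $Y$.

If $\Sigma$ satisfies (R1), then $\mathcal H^n(\Sigma\cap Y)\le CM$. Take the least $j\ge1$ with $(4/3)^j\ge CM+1$. Then $\mathcal H^n(Y\setminus\Sigma)\ge1$, and so
$$(\omega_1\wedge\omega_2)(Y\setminus\Sigma)\ge C^{-j}\ge M^{-C'}.\qquad∎$$

In the same examples, $\int_Y(k_1k_2)^p\,d\mathcal H^n\ge(4/3)^jC^{-2pj}$. So the estimate of Corollary 3 fails when $p=q>0$ is small enough.
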